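\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bb}{\mathfrak B}
\newcommand{\gb}{\bar\gamma}
\newcommand{\Nb}{\bar N}
\newcommand{\wb}{\bar w}
\newcommand{\g}{\mathbf g}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Landau damping and Jeans instability]{Landau damping and Jeans instability in matter-dominated spacetimes}
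\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study perturbations without symmetry of the flat FLRW solutions of the Einstein--Vlasov system on an $n$-torus, with massive particles of bounded momentum and zero cosmological constant. For $n=3$, all of these solutions are nonlinearly unstable: the density contrast follows the $t^{2/3}$ law of linear theory until it reaches a size independent of the perturbation. For $n\ge5$, all of them are future stable: the density contrast decays by Landau damping and the spacetime approaches the Einstein--de Sitter universe. For $n=4$, instability occurs when the torus exceeds the Jeans length.
\end{abstract}

\maketitle

\section{Introduction}

Collisionless self-gravitating matter in $n+1\ge4$ dimensions is described by the Einstein--Vlasov system
\begin{equation}\label{eq:EV}
\Ric[\g]-\tfrac12\Scal[\g]\,\g=T[f],\qquad T_{\alpha\beta}[f]=\int f\,p_\alpha p_\beta\,d\mathrm{vol}_p .
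\end{equation}
Here $f\ge0$ is a function on the future unit mass shell that is constant along the geodesic flow. Let $\T^n=\R^n/\Lambda$ be a flat torus and let $0\le\mu\in C_c^\infty(\R^n)$ be radial and nonzero. In terms of the spatial covariant momentum $p$, the associated flat Friedmann--Lema\^\i tre--Robertson--Walker (FLRW) solution on $(0,\infty)\times\T^n$ is
\begin{equation}\label{eq:FLRW}
\begin{gathered}
\g=-dt^2+a_\mu(t)^2\,dx^2,\qquad f=\mu(p),\\
\frac{n(n-1)}2\,\frac{\dot a_\mu^2}{a_\mu^2}=a_\mu^{-n}\int\mu\,\sqrt{1+a_\mu^{-2}|p|^2}\,dp,\qquad \dot a_\mu>0 .
\end{gathered}
\end{equation}
For large times, $a_\mu\simeq t^{2/n}$ and the metric approaches the Einstein--de Sitter universe. For $n=3$, this is the standard model of the epoch dominated by dark matter.

We ask whether \eqref{eq:FLRW} is stable toward the future. An initial data set consists of a metric, a second fundamental form and a distribution function, all smooth and satisfying the constraints. We fix any $R$ with $\supp\mu\subset\{|p|<R\}$, consider data with $f$ supported in $\{|p|\le R\}$, and use the $C^\infty$ topology. Inhomogeneity is measured by the energy density $\rho$ on Cauchy hypersurfaces of constant mean curvature (CMC). Such a hypersurface is determined by its nonzero mean curvature, so this involves no choice of coordinates.

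\begin{theorem}[Summary of the main results]\label{thm:intro}
Consider the data induced by \eqref{eq:FLRW} on any slice $\{t=t_1\}$.
\begin{enumerate}
\item[(a)] Let $n=3$. There is $c>0$ such that every neighbourhood of these data contains data whose future development has a CMC Cauchy hypersurface with $\max\rho\ge(1+c)\min\rho>0$.
\item[(b)] Let $n\ge5$. All data in some neighbourhood have future causally geodesically complete developments. These are eventually foliated by CMC hypersurfaces and approach an Einstein--de Sitter universe. For every $\lambda'<1/n$ one has $\max\rho/\min\rho=1+O(t^{-\lambda'})$, where $2/t$ is the mean curvature.
\item[(c)] Let $n=4$. The conclusion of (a) holds if the torus admits a wave vector $k\ne0$ with $|k|^2<\frac43\int\mu\,|p|^{-2}dp$.
\end{enumerate}
\end{theorem}

Thus all flat FLRW solutions in a given dimension $n\ge3$ are stable if and only if $n\ge5$. The one case we do not decide is $n=4$ on a torus that violates the condition in (c). Theorems \ref{thm:stable} and \ref{thm:growth} give quantitative versions of (b) and (a). The latter justifies the linear growth law of structure formation for the full system \eqref{eq:EV}. To our knowledge, neither nonlinear stability nor nonlinear instability of \eqref{eq:FLRW} was previously known without symmetry restrictions in any dimension $n\ge3$.

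\subsection{Connection to previous work}

\subsubsection{The Jeans instability}
Linear theory predicts that density perturbations of the three-dimensional Einstein--de Sitter universe combine the modes $t^{2/3}$ and $t^{-1}$. This goes back to Lifshitz \cite{Lif46} for dust; see \cite{Gil66} for collisionless matter and \cite{Pee80} for a textbook account. Nonlinear results for Newtonian fluids include \cite{LS22}. For the Einstein--Euler system, Bernhardt, Fajman and Wyatt \cite{BFW26} recently proved stability for polytropic index above $3$, confirming the numerics of \cite{FM26}, and conjectured instability for smaller index. The pressure of \eqref{eq:FLRW} scales like that of a polytrope of index $n/2$, so Theorem \ref{thm:intro}(a) is consistent with their conjecture.

\subsubsection{Newtonian kinetic theory}
Nonlinear Landau damping on a static torus is due to Mouhot and Villani \cite{MV11}, and nonlinear instability of homogeneous plasmas to Guo and Strauss \cite{GS95}. The cosmological Vlasov--Poisson system has global solutions by \cite{RR94}. Rein \cite{Rei97} proved stability of the linearly expanding models, but had to exclude the flat one. The result closest to Theorem \ref{thm:intro}(b) is that of Fajman and Urban \cite[Appendix B]{FU26}. They show that expansion acts as a coupling constant $a^{4-n}$ in the Vlasov--Poisson system, and obtain Landau damping for $n\ge4$ for Gevrey data under a Penrose condition. They also argue heuristically that damping fails for gravitating matter when $n=3$. Our result concerns the Einstein equations and needs smallness only in a Sobolev norm.

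\subsubsection{The Einstein--Vlasov system}
Future stability is known for accelerated expansion \cite{Rin13} and near the linearly expanding Milne model \cite{AF20}. For \eqref{eq:FLRW}, spatially homogeneous perturbations were treated in \cite{Nun10}. Taylor \cite{Tay24} proved stability of the massless analogue on $\R^3$ in spherical symmetry, using dispersion. Phase mixing on a fixed FLRW background is studied in \cite{TV25}, and nonlinear phase mixing near the Schwarzschild spacetime in \cite{Eo26}.

\subsection{Organisation}
Section \ref{sec:prelim} fixes the gauge, states the precise theorems and outlines the proofs. Section \ref{sec:geom} estimates the geometry in terms of the matter for all $n\ge3$. Sections \ref{sec:damp} and \ref{sec:jeans} treat $n\ge5$ and $n=3$, and Appendix \ref{sec:four} treats $n=4$.

\section{Preliminaries, main theorems and proof overview}\label{sec:prelim}

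\subsection{Notation and fundamentals}
We set
\[
s=n+3,\quad m=\frac2{n-2},\quad a=\eta^m,\quad \Hc=\frac m\eta,\quad M=\frac{n(n-1)m^2}2,
\]
where $\eta$ is the time coordinate introduced below and $'=d/d\eta$. After rescaling $x$, and with it $\Lambda$ and $R$, we may assume $\int\mu\,dp=M$.

We write $\|\cdot\|_r$ for the norm of $H^r(\T^n)$, applied to tensors componentwise. With $\Bb=\{q\in\R^n:|q|<R+2\}$, the norm of $H^r(\T^n\times\Bb)$ is $[\,\cdot\,]_r$. The mean of $u$ with respect to $dx$ is $\bar u$, and $u^\sharp=u-\bar u$. The flat Laplacian is $\Delta_0$, and $|\gamma|=\det\gamma$. Constants may depend on $n,\Lambda,\mu,R$ and on the decay rate $\lambda$ below. They never depend on the initial time $\eta_0$ or the data size $\eps$.

We use the standard product, commutator and composition estimates in Sobolev spaces. In particular,
\begin{equation}\label{eq:product}
\|uv\|_0\lesssim\|u\|_{r_1}\|v\|_{r_2}\qquad(r_1,r_2\ge0,\ r_1+r_2>n/2).
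\end{equation}
If $\del_\eta u+U\cdot\del u=g$ in $D$ variables and $r>D/2+1$, then
\begin{equation}\label{eq:transport}
\|u\|_{H^r}'\le C\|\del U\|_{H^{r-1}}\|u\|_{H^r}+\|g\|_{H^r}.
\end{equation}
On $\T^n\times\Bb$, this applies when $U$ is tangent to the boundary or $u$ vanishes near it.

\subsection{Transforming the Einstein--Vlasov system}
We use a CMC foliation with spatially harmonic coordinates, as in \cite{AM03}. Write
\begin{equation}\label{eq:metric}
\g=a^2\big(-N^2d\eta^2+\gamma_{ij}(dx^i+\beta^id\eta)(dx^j+\beta^jd\eta)\big).
\end{equation}
Let $\n$ be the future unit normal and $K$ the second fundamental form, with positive trace for expansion. The gauge conditions are
\begin{equation}\label{eq:gauge}
K=a(\Hc\gamma+\Sigma),\quad\tr\Sigma=0,\qquad\Delta x^i=0,\qquad\bar\beta=0 .
\end{equation}
Here and below, indices, traces, tracefree parts ($\mathrm{TF}$) and the operators $\nabla,\Delta$ refer to $\gamma$.

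With $w=(1+a^{-2}\gamma^{ij}p_ip_j)^{1/2}$, particles follow the Hamiltonian $aNw-\beta^ip_i$. The Vlasov equation is therefore
\begin{equation}\label{eq:vlasov}
\begin{gathered}
\del_\eta f+V\cdot\del_xf+F\cdot\del_pf=0,\qquad V^i=\frac{Np^i}{aw}-\beta^i,\\
F_i=-aw\,\del_iN+\frac{Np^jp^k}{2aw}\,\del_i\gamma_{jk}+p_j\del_i\beta^j .
\end{gathered}
\end{equation}
The rescaled moments are
\[
(\varrho,J_i,\Pi_{ij})=|\gamma|^{-1/2}\int f\,\Big(w,\ \frac{p_i}a,\ \frac{p_ip_j}{a^2w}\Big)\,dp .
\]
Thus $\varrho=a^n\rho$, and we call $\delta=\varrho/M-1$ the density contrast. Since $a^{n-2}=\eta^2$, the constraint, evolution and Raychaudhuri equations read
\begin{subequations}
\begin{gather}
\Scal[\gamma]=2\eta^{-2}(\varrho-M)+|\Sigma|^2,\qquad\nabla^j\Sigma_{ij}=-\eta^{-2}J_i,\label{eq:con}\\
(\del_\eta-\mathcal L_\beta)\gamma=2N\Sigma+2(N-1)\Hc\gamma,\label{eq:gamma}\\
\begin{aligned}
(\del_\eta-\mathcal L_\beta)\Sigma+(n-1)\Hc\Sigma={}&\big(\nabla^2N-N\Ric[\gamma]+\eta^{-2}N\Pi\big)^{\mathrm{TF}}\\
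&+2N\,\Sigma\gamma^{-1}\Sigma-(n-2)(N-1)\Hc\Sigma,
\end{aligned}\label{eq:Sigma}\\
\eta^2\Delta N=\frac{n^2m^2}2(N-1)+N\mathcal V,\quad\mathcal V=\eta^2|\Sigma|^2+\frac{(n-2)(\varrho-M)+\tr\Pi}{n-1}.\label{eq:lapse}
\end{gather}
Differentiating $\Delta x^i=0$ in time and using \eqref{eq:con} and \eqref{eq:gamma} gives, for the scalar functions $\beta^i$,
\begin{equation}\label{eq:shift}
\Delta\beta^i=2N\Sigma^{jk}\Gamma^i_{jk}-2\Sigma^{ij}\del_jN+2\eta^{-2}NJ^i+(n-2)\Hc\nabla^iN .
\end{equation}
\end{subequations}
In harmonic coordinates, $\Delta=\gamma^{kl}\del_k\del_l$ on scalars, and
\begin{equation}\label{eq:ricci}
\Ric[\gamma]_{ij}=-\tfrac12\gamma^{kl}\del_k\del_l\gamma_{ij}+Q_{ij}(\gamma,\del\gamma)
\end{equation}
with $Q_{ij}$ quadratic in $\del\gamma$. The solution \eqref{eq:FLRW} has $\Sigma=0$ and $\varrho=M$. Its rescaled metric is hence $\gamma_\mu=(a_\mu/a)^2I=(1+O(a^{-2}))I$.

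We measure the geometry and the matter by
\begin{gather*}
e=\eta\big(\|\del\gamma\|_s+\|\Sigma\|_s\big),\qquad d=\|\varrho^\sharp\|_s+d_1,\\
d_1=\|J\|_s+\|\Pi^{\mathrm{TF}}\|_s+\|(\tr\Pi)^\sharp\|_s,\qquad d_0=\|\tr\Pi\|_s .
\end{gather*}

\begin{ass}[Bootstrap assumption]\label{ass:boot}
For a sufficiently small fixed $\eps_1>0$,
\[
\eta^{-1}+a^{-1}+\|\gamma-I\|_{s+1}+e+d+d_0\le\eps_1 .
\]
\end{ass}

\subsection{Local well-posedness}\label{subsec:lwp}
We use two standard facts; see \cite{CB71,Rin13}. First, every initial data set has a maximal globally hyperbolic development. Second, Cauchy stability holds. That is, suppose data with uniformly bounded supports converge in $C^\infty$ to those of \eqref{eq:FLRW} at $t_1$, and fix $k\in\mathbb N$ and a compact interval $\mathcal I\subset(0,\infty)$ containing $t_1$. Then the developments eventually contain a copy of $\mathcal I\times\T^n$, on which the solutions converge to \eqref{eq:FLRW} in $C^k$.

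\begin{lemma}[Existence of the gauge and continuation criterion]\label{lem:lwp}
If data satisfy the first three conditions in \eqref{eq:gauge} at $\eta_0$, their development has the form \eqref{eq:metric}--\eqref{eq:gauge} for $\eta$ near $\eta_0$. If this solution satisfies Assumption \ref{ass:boot} on $[\eta_0,\eta_1)$ with $\eta_1<\infty$, it extends beyond $\eta_1$.
\end{lemma}

\begin{proof}
The linearised mean curvature operator is $\Delta_g-|K|_g^2-\Ric[\g](\n,\n)$, where $g=a^2\gamma$. It is invertible because $K\ne0$ and $\Ric[\g](\n,\n)\ge0$. The implicit function theorem gives nearby CMC slices, and their lapse is positive by the maximum principle. On each slice, the harmonic functions of the form $x^i+(\text{periodic})$ are unique up to constants, and they remain coordinates for a short time. The constants are fixed by $\bar\beta=0$.

Under Assumption \ref{ass:boot}, Lemma \ref{lem:ell} bounds $N$ and $\beta$ in $H^{s+2}$. On $[\eta_0,\eta_1)$ we thus have $|F|\le C(1+|p|)$, so the support of $f$ stays bounded, and so does $\|f\|_{H^s}$ by \eqref{eq:transport}. For $r>s$, let $E_r=\|\del\gamma\|_r+\|\Sigma\|_r+\|f\|_{H^r}$. Since $E_s$ is bounded, the tame product estimates make the estimates of Section \ref{sec:geom} linear in $E_r$ when they are performed at order $r$. Together with the Vlasov equation, they give $\|N\|_{r+2}+\|\beta\|_{r+2}\le C_r(1+E_r)$ and $E_r(\eta)\le C_r+C_r\int_{\eta_0}^\eta E_r$. All derivatives therefore stay bounded. The solution induces smooth data at $\eta_1$, to which the first part applies.
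\end{proof}

\subsection{Main theorems}
We consider data in the above gauge at a time $\eta_0$ that satisfy
\begin{equation}\label{eq:data}
\eta_0\big(\|\gamma-\gamma_\mu\|_{s+1}+\|\Sigma\|_s\big)+[f-\mu]_s\le\eps,\qquad\supp f\subset\{|p|\le R\}.
\end{equation}

\begin{theorem}[Landau damping for $n\ge5$]\label{thm:stable}
Let $n\ge5$ and $0<\lambda<\frac1{n-2}$. Assume \eqref{eq:data} with $\eps_*:=\eps+\eta_0^{-1/(n-2)}$ sufficiently small. Then the solution exists for all $\eta\ge\eta_0$ and is future causally geodesically complete. There is a constant metric $\gamma_\infty=I+O(\eps_*)$ such that
\[
\|\gamma-\gamma_\infty\|_{s+1}+\|N-1\|_{s+2}+\eta^2\|\beta\|_{s+2}+e+\|\delta\|_s\lesssim\eps_*(\eta/\eta_0)^{-\lambda}.
\]
Moreover, $f(\eta)$ converges weak-$*$ in $L^\infty$ to a function of $p$ alone.
\end{theorem}

\begin{theorem}[The growth law for $n=3$]\label{thm:growth}
Let $n=3$ and $\theta(\eta)=\eps(\eta/\eta_0)^2$. There is $\theta_0>0$ such that, for all sufficiently large $\eta_0$ and all data satisfying \eqref{eq:data}, the solution exists as long as $\theta\le\theta_0$. On this interval,
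\begin{equation}\label{eq:growth}
\Big\|\delta(\eta)-\Big(\frac35\Big(\frac\eta{\eta_0}\Big)^2+\frac25\Big(\frac\eta{\eta_0}\Big)^{-3}\Big)\delta(\eta_0)\Big\|_{s-1}\lesssim(\theta+\eta_0^{-1})\,\theta .
\end{equation}
\end{theorem}

Since $t\simeq\eta^{n/(n-2)}$, the limiting rate in Theorem \ref{thm:stable} is $t^{-1/n}$. We do not claim that it is optimal for $\delta$. The two modes in \eqref{eq:growth} are $t^{2/3}$ and $t^{-1}$, and for fixed $\eta_0$ the formula holds up to $t\simeq\eps^{-3/2}$.

\subsection{Proof overview and discussion}
During one Hubble time, a particle travels a comoving distance of order $\eta/a=\eta^{1-m}$. This tends to infinity for $n\ge5$ and to zero for $n=3$, which explains the dichotomy.

\subsubsection{The geometry}
We separate means from oscillations, as in \cite{Ber25,BFW26}, and use a corrected wave energy of the type introduced in \cite{CM01}. The outcome is that $e$ is damped, with $d$ as its source.

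\subsubsection{The mixing regime}
For $n\ge5$ we commute with a rescaled Galilean boost, in the spirit of \cite{Smu16,TV25}. The coupling $a^{4-n}$ identified in \cite{FU26} equals $\tau^{-2}$ for $\tau=\eta^{1-m}$. This is just weak enough for any polynomial decay of $\delta$ to suffice. The new obstacle is gravitational radiation, which cannot disperse on a torus and, for large $n$, exerts a force that decays too slowly. Since massive particles are slower than light, this force is nonresonant, and we remove it by a change of momentum variable. This combines the normal form idea of \cite{Sha85} with the nonresonance exploited in \cite{BGP04}.

\subsubsection{The unstable regime}
For $n=3$, momenta are displaced by up to $\eps^{-1/2}$, so $f-\mu$ does not stay small. We instead view the matter as a continuum of streams, as in the multiphase formulation of \cite{Gre96}; see \cite{BEH26} for its use in Newtonian instability problems. Exact dust streams would cost a derivative in the Einstein equations, compare \cite{HS15}. We therefore drive the streams by the lapse alone, which is one derivative smoother than $\gamma$, and keep the other forces in a kinetic remainder. This gives the sharp growth rate at top order.

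\section{Estimates for the geometry}\label{sec:geom}

In this section, $n\ge3$ and Assumption \ref{ass:boot} holds.

\begin{lemma}[Constraint, lapse and shift]\label{lem:ell}
One has
\begin{gather}
|\bar\varrho-M|\lesssim e^2,\qquad|\Nb-1|\lesssim d+e^2+d_0,\label{eq:means}\\
\|\Scal[\gamma]\|_s+\|N^\sharp\|_{s+2}+\|\beta\|_{s+2}\lesssim\eta^{-2}(d+e^2),\label{eq:ell}\\
\Big\|\eta^2\Delta_0N-\frac{n-2}{n-1}\varrho^\sharp\Big\|_s\lesssim e^2+d_1+\big(\eta^{-1}+\|\gamma-I\|_s+d+d_0\big)d.\label{eq:poisson}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:ricci} and an integration by parts, the mean of $\Scal[\gamma]$ is $O(\eta^{-2}e^2)$. Then \eqref{eq:con} gives the bounds on $\bar\varrho$ and $\Scal[\gamma]$. It follows that $\|\mathcal V\|_s\lesssim d+e^2+d_0$ and $\|\mathcal V^\sharp\|_s\lesssim d+e^2$. Evaluating \eqref{eq:lapse} at the extrema of $N$ yields $|N-1|\lesssim\|\mathcal V\|_{L^\infty}$, which proves \eqref{eq:means}.

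For any function $u$,
\begin{equation}\label{eq:flat}
\Delta_0u=(\Delta u)^\sharp-\big((\gamma^{-1}-I)^{kl}\del_k\del_lu\big)^\sharp,
\end{equation}
and hence $\|u^\sharp\|_{s+2}\lesssim\|(\Delta u)^\sharp\|_s$. We apply this to
\[
\eta^2(\Delta N)^\sharp=\tfrac12n^2m^2N^\sharp+\Nb\mathcal V^\sharp+(N^\sharp\mathcal V)^\sharp
\]
and absorb the terms containing $N^\sharp$, since $\eta$ is large. This bounds $N^\sharp$, and \eqref{eq:shift} then bounds $\beta$. Inserting these bounds into the last identity and \eqref{eq:flat} gives \eqref{eq:poisson}.
\end{proof}

Let $h=\gamma^\sharp$, let $\gb^{kl}$ be the inverse of $\gb$, and put $\bar\Delta=\gb^{kl}\del_k\del_l$ and $\zeta=\eta^{-2}(d+e)$.

\begin{prop}[Evolution of the metric]\label{prop:wave}
There is a quantity $\mathfrak e\simeq e$ such that
\begin{equation}\label{eq:energy}
\eta\,\mathfrak e'\le-\Big(\frac m2-C\eps_1\Big)\mathfrak e+Cd .
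\end{equation}
Moreover,
\begin{gather}
\eta|\gb'|\lesssim d+e+d_0,\qquad\eta\big|(|\gb|^{-1/n}\gb)'\big|\lesssim d+e,\label{eq:moduli}\\
\|\del_\eta h-2\Nb\Sigma^\sharp\|_s+\|\del_\eta\Sigma^\sharp-\tfrac12\Nb\bar\Delta h\|_{s-1}\lesssim\zeta.\label{eq:freewave}
\end{gather}
\end{prop}

\begin{proof}
Write $\Ric^{\mathrm{TF}}=\Ric-\frac1n\Scal\,\gamma$ in \eqref{eq:Sigma}. By \eqref{eq:ricci} and Lemma \ref{lem:ell}, with $\kappa=\frac{n-1}{n-2}=1+\frac m2$,
\begin{equation}\label{eq:system}
\begin{gathered}
(\del_\eta-\beta\cdot\del)\gamma=2N\Sigma+G_1,\qquad
(\del_\eta-\beta\cdot\del)\Sigma=\frac N2\gamma^{kl}\del_k\del_l\gamma-\frac{2\kappa}\eta\Sigma+G_2,\\
\|G_1-2(\Nb-1)\Hc\gb\|_{s+1}+\|G_2\|_s\lesssim\eta^{-2}(d+\eps_1e).
\end{gathered}
\end{equation}
The oscillating parts of these equations give \eqref{eq:freewave}. The mean of the first gives $\gb'=2(\Nb-1)\Hc\gb+O((d+e)/\eta)$, and hence \eqref{eq:moduli}.

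Contracting the tensor indices of $\Sigma$ and $h$ with the Euclidean metric, define
\[
\mathcal E=\sum_{|\alpha|\le s}\int|\del^\alpha\Sigma|^2+\frac14\gamma^{kl}\,\del_k\del^\alpha h\cdot\del_l\del^\alpha h+\frac\kappa\eta\,\del^\alpha\Sigma\cdot\del^\alpha h\;dx .
\]
By the Poincar\'e inequality, $\mathcal E\simeq\eta^{-2}e^2$. Call the first two parts $\mathcal E_1$ and $\mathcal E_2$, and differentiate using \eqref{eq:system}. The top-order terms cancel after an integration by parts. The friction contributes $-4\kappa\mathcal E_1/\eta$, and the principal terms from the third part contribute at most $2\kappa(\mathcal E_1-\mathcal E_2)/\eta$. The terms $G_1,G_2$ contribute $O(\eta^{-2}(d+\eps_1e)\mathcal E^{1/2})$. Every other term is bounded by a constant times
\[
\big(\|\del\gamma\|_s+\|\del N\|_s+\|\beta\|_{s+1}+\|\del_\eta\gamma\|_{L^\infty}+\eta^{-1}|\Nb-1|+\eta^{-2}\big)\mathcal E\lesssim\eps_1\eta^{-1}\mathcal E .
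\]
Thus $\mathcal E'\le-(2\kappa-C\eps_1)\eta^{-1}\mathcal E+C\eta^{-2}d\,\mathcal E^{1/2}$, and we take $\mathfrak e=\eta\,\mathcal E^{1/2}$.
\end{proof}

\section{Nonlinear damping}\label{sec:damp}

Let $n\ge5$, so that $\tau=\eta/a=\eta^{1-m}$ is increasing. We work under Assumption \ref{ass:boot} and assume in addition that $\supp f\subset\{|p|\le R+1\}$. Put $\sigma=d+e+d_0+a^{-1}$. For a function on $\T^n\times\Bb$, we write $G=O_r(c)$ if $\sup_{q\in\Bb}\|\del_q^\alpha G(\cdot,q)\|_r\lesssim_\alpha c$ for every $\alpha$.

\subsection{Removing the gravitational waves}
For $q\in\Bb$, let $\wb=(1+a^{-2}\gb^{ij}q_iq_j)^{1/2}$ and $v=\gb^{-1}q/(a\wb)$. Since $|v|\lesssim a^{-1}$, the constant coefficient operator $\bar\Delta-(v\cdot\del_x)^2$ is uniformly elliptic. Inverting it on functions of mean zero, we define
\[
u=\big(\bar\Delta-(v\cdot\del_x)^2\big)^{-1}\big(2\Sigma^\sharp-v\cdot\del_xh\big),\qquad b=\tfrac12a\wb\,v^jv^k\,\del_xu_{jk}.
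\]
Then $u=O_{s+2}(e/\eta)$ and $b=O_{s+1}(e/(a\eta))$. Hence $q\mapsto q+b$ maps $\Bb$ diffeomorphically onto a set containing the momentum support of $f$. The function $\tilde f(\eta,x,q)=f(\eta,x,q+b)$ vanishes near $\del\Bb$.

\begin{lemma}[Normal form]\label{lem:nf}
One has $\mathbf T\tilde f=0$ for $\mathbf T=\del_\eta+\tilde V\cdot\del_x+\tilde F\cdot\del_q$, where
\[
\tilde V=\Nb v+O_s(\sigma/\eta),\qquad\tau\tilde F=O_s(\sigma/\eta).
\]
\end{lemma}

\begin{proof}
By the chain rule,
\[
\tilde V=V|_{p=q+b},\qquad\tilde F=(I+\del_qb)^{-1}\big(F|_{p=q+b}-(\del_\eta+\tilde V\cdot\del_x)b\big).
\]
From \eqref{eq:vlasov} and \eqref{eq:ell},
\[
\tilde V=\Nb v+O_s\Big(\frac e{a\eta}+\zeta\Big),\qquad F|_{p=q+b}=\tfrac12\Nb a\wb\,v^jv^k\del_xh_{jk}+O_s(a\zeta).
\]
By \eqref{eq:moduli}, a time derivative falling on $a$, $\gb$, $\wb$ or $v$ gains a factor $\eta^{-1}$. Therefore \eqref{eq:freewave} gives
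\[
(\del_\eta+\Nb v\cdot\del_x)(2\Sigma^\sharp-v\cdot\del_xh)=\Nb\big(\bar\Delta-(v\cdot\del_x)^2\big)h+O_{s-1}(\zeta),
\]
and then $(\del_\eta+\Nb v\cdot\del_x)u=\Nb h+O_{s+1}(\zeta)$. No time derivative of $\Nb$ occurs here. Consequently
\[
(\del_\eta+\tilde V\cdot\del_x)b=\tfrac12\Nb a\wb\,v^jv^k\del_xh_{jk}+O_s(\zeta).
\]
The terms linear in $h$ cancel, so $\tilde F=O_s(a\zeta)$. Finally, $\tau a\zeta=(d+e)/\eta$.
\end{proof}

\subsection{Commuted energies}
Consider the mutually commuting vector fields
\[
X_i=\del_{x^i},\qquad Y_i=\del_{x^i}+(1-m)\tau^{-1}\gb_{ij}\del_{q_j},
\]
and denote any of them by $L$. Let $A^2$ be the sum of $\|L^\alpha\tilde f\|_{L^2}^2$ over $1\le|\alpha|\le s$. Let $B^2$ be the part of this sum in which $L^\alpha$ contains at least one $Y_i$.

\begin{lemma}[Differential bounds and moments]\label{lem:AB}
As long as $A\le1$,
\[
\eta A'\le C\sigma A,\qquad\eta B'\le-(1-m)B+C\sigma A,\qquad d+d_0\lesssim B+a^{-1}.
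\]
\end{lemma}

\begin{proof}
For $\mathbf T_0=\del_\eta+a^{-1}\gb^{ij}q_j\del_{x^i}$, the identity $a\tau=\eta$ gives
\[
[\mathbf T_0,X_i]=0,\qquad[\mathbf T_0,Y_i]=-\frac{1-m}\eta Y_i+\gb'_{ij}\gb^{jk}(Y_k-X_k).
\]
Write $\mathbf T-\mathbf T_0=\sum_lZ^lL_l$. By Lemma \ref{lem:nf}, each $Z^l$ is $O_s(\sigma/\eta)$, apart from the contribution $(\Nb/\wb-1)\gb^{-1}q/a$. That term is independent of $x$ and is $O_s(\sigma/a)$, so applying $L$ to it gains a factor $\tau^{-1}$. Thus $LZ^l=O_{s-1}(\sigma/\eta)$ in all cases. In particular, the divergence of $(\tilde V,\tilde F)$ is $O(\sigma/\eta)$.

If $L^\alpha$ contains $\ell$ factors of type $Y$, repeated commutation gives
\[
\mathbf TL^\alpha\tilde f=-\frac{(1-m)\ell}\eta L^\alpha\tilde f+\sum(L^{\alpha_1}c)\,L^{\alpha_2}\tilde f,
\]
with coefficients $c=O_{s-1}(\sigma/\eta)$, $|\alpha_2|\ge1$ and $|\alpha_1|+|\alpha_2|\le s$. For each $q$, apply \eqref{eq:product} with $r_1=s-1-|\alpha_1|$ and $r_2=s-|\alpha_2|$. After integrating in $q$, the sum is $O(\sigma A/\eta)$ in $L^2$. This proves both differential inequalities.

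Since $\|f\|_{L^\infty}\lesssim1$ is conserved, $\|\tilde f\|_{L^2_qH^s_x}\lesssim1+A$. Change variables to $q$ in the moments. This gives $\|J\|_s+\|\Pi\|_s\lesssim a^{-1}$. It also gives
\[
\Big\|\varrho-|\gb|^{-1/2}\int\tilde f\,dq\Big\|_s\lesssim a^{-1},
\]
because $|\gamma|^{-1/2}w\det(I+\del_qb)=|\gb|^{-1/2}+O_s(e/\eta+a^{-2})$ and $a\le\eta$. Finally, $\del_{x^i}\int\tilde f\,dq=\int Y_i\tilde f\,dq$, so the oscillating part of $\int\tilde f\,dq$ is $O(B)$ in $H^s$.
\end{proof}

\subsection{Closing the bootstrap argument}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Add $A\le\eps_1$ to the bootstrap assumptions. At $\eta_0$, \eqref{eq:data} and the chain rule give $[\tilde f]_s\lesssim1$ and $[\del_x\tilde f]_{s-1}\lesssim\eps$. Since $1-m\ge\frac m2=\frac1{n-2}$, we have $A(\eta_0)\lesssim\eps+\tau(\eta_0)^{-1}\le\eps_*$. The quantities in Assumption \ref{ass:boot} are also $O(\eps_*)$ initially.

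For a constant $C_1\ge1$, let $\mathcal S=\mathfrak e+C_1(B+a^{-1})$. By \eqref{eq:energy} and Lemma \ref{lem:AB}, we have $\sigma\lesssim\mathcal S$ and
\[
\eta\,\mathcal S'\le-\frac m2\mathcal S+C(B+a^{-1})+CC_1\eps_1\mathcal S .
\]
Choosing first $C_1$ large and then $\eps_1$ small gives $\eta\,\mathcal S'\le-\lambda\mathcal S$. Hence
\[
\sigma+B\lesssim\eps_*(\eta/\eta_0)^{-\lambda},\qquad\int\sigma\,\frac{d\eta}\eta\lesssim\eps_* .
\]
Lemma \ref{lem:AB} now gives $A\lesssim\eps_*$, and \eqref{eq:moduli} gives $|\gb-I|\lesssim\eps_*$. By Lemma \ref{lem:nf}, $q$ has total variation $O(\eps_*)$ along each trajectory, so $f$ is supported in $\{|p|\le R+C\eps_*\}$. For small $\eps_*$, this strictly improves all bootstrap assumptions, and Lemma \ref{lem:lwp} gives global existence. By \eqref{eq:moduli}, $\gb$ has a limit $\gamma_\infty$, and the stated estimate follows from Lemma \ref{lem:ell}.

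The momentum converges along each trajectory, and the flow preserves $dx\,dp$. So $\int f\psi\,dx\,dp$ converges for test functions $\psi(p)$. A test function with zero mean in $x$ has the form $\del_{x^i}\Psi^i$, and
\[
\int\tilde f\,\del_{x^i}\Psi^i=-\int\Psi^i\,Y_i\tilde f+O(\tau^{-1})\longrightarrow0 .
\]
Since $f$ is bounded and $b\to0$ in $C^1$, the weak-$*$ convergence follows.

Finally, let $c$ be an affinely parametrised future causal geodesic with energy $\varpi=-\g(\dot c,\n)$ and spatial covariant momentum $p$. Then $\varpi^2-a^{-2}|p|_\gamma^2$ is constant. Hamilton's equations and \eqref{eq:gamma} give
\[
(\varpi^2)'=-2a^{-2}N\big(\Sigma^{ij}p_ip_j+\Hc|p|^2_\gamma\big)-2a^{-1}\varpi\,p^i\del_iN\le C\frac\sigma\eta\,\varpi^2 .
\]
So $\varpi$ is bounded, and the affine length $\int aN\varpi^{-1}d\eta$ is infinite. In particular, the foliation covers the entire future of the initial slice.
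\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(b)]
Fix $\eta_0$ and $\eps$ for which Theorem \ref{thm:stable} applies with $R+1$ in place of $R$. Take any sequence of data converging to the FLRW data at $t_1$. By Cauchy stability and the construction in Lemma \ref{lem:lwp}, their developments eventually contain a CMC slice with harmonic coordinates on which \eqref{eq:data} holds. The support condition holds because $p$ is conserved along FLRW geodesics. Theorem \ref{thm:stable} therefore applies on a neighbourhood. Any larger $\lambda<\frac1{n-2}$ is obtained on the same neighbourhood: since $\mathcal S$ decays, the coefficient $C\eps_1$ in \eqref{eq:energy} tends to zero, and we argue as follows.

The terms multiplied by $A$ in the estimate for $B$ may be bounded more precisely. The proofs of Lemmas \ref{lem:nf} and \ref{lem:AB} show that $e$ enters them only as $e^2+e/a$, except through $\gb'$, which also contains $2\Nb\bar\Sigma$. Taking the mean of \eqref{eq:Sigma} gives $\eta(\eta\bar\Sigma)'=-(2\kappa-1+o(1))\eta\bar\Sigma+O(e^2+d^2+a^{-2})$. If $\lambda>m/4$, these terms are $O(\eta^{-m/2})$. Hence $\eta B'\le-(1-m-C\eps_*)B+O(\eta^{-m/2})$. For $n\ge6$ this gives $B=O(\eta^{-m/2})$, once $\eps_*$ is small.

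For $n=5$ we must also remove the loss $C\eps_*$. It comes from coefficients of size $d/\eta$. In $\Nb-1$ the term $d$ occurs only quadratically, as the mean of \eqref{eq:lapse} shows, and the shift contributes only $d/(a\eta)$. This leaves the force $-a\,\del_xN$, for which \eqref{eq:lapse} at order $s-1$ gives
\[
\eta^2\|\del N\|_s\lesssim\|\varrho^\sharp\|_{s-1}+e^2+a^{-1}.
\]
We use this gain of one derivative in Lemma \ref{lem:five} below, which gives $B=O(\eta^{-\lambda})$ for every $\lambda<m/2$. In both cases \eqref{eq:energy} and Lemmas \ref{lem:ell} and \ref{lem:AB} yield the asserted rate.
\end{proof}

\begin{lemma}[The rate for $n=5$]\label{lem:five}
Let $n=5$, and suppose Theorem \ref{thm:stable} has been applied with some $\lambda$ close to $\frac13$ and with $\eps_*$ small. Then $B=O(\tau^{-1+\iota})$ for every $\iota>0$, with a constant that may depend on the solution.
\end{lemma}

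\begin{proof}
Here $\tau=\eta^{1/3}$ and $a=\tau^2$. We know $d+e+B=O(\tau^{-3\lambda})$. By the preceding discussion,
\begin{equation}\label{eq:Bfive}
\eta B'\le-\tfrac13B+C\|r^\sharp\|_{s-1}+O(\tau^{-1}),\qquad r=\int\tilde f\,dq .
\end{equation}
Since $\|r^\sharp\|_s\lesssim B$, the modes $|k|>k_0$ contribute at most $CB/k_0$. It is therefore enough to prove $\hat r_k=O(\tau^{-1})$ for each fixed $k\ne0$.

We have $\tilde V=S'q+O_s(a^{-3}+e/(a\eta)+\zeta)$ with $S=\int_{\eta_0}^\eta a^{-1}\Nb\gb^{-1}$. The error is $O(a^{-1}\tau^{-3})$, while $\tilde F=O_s(a^{-1}\tau^{-2-3\lambda})$ and $d\tau=\frac13a^{-1}d\eta$. In the variables $(x-Sq,q)$, the derivative of the characteristic field is thus $O(\tau^{-3\lambda})\,d\tau$ in the block $\del(x-Sq)/\del q$. It is $O(\tau^{-2-3\lambda})\,d\tau$ in the opposite block and $O(\tau^{-1-3\lambda})\,d\tau$ on the diagonal. In particular, $x-Sq$ and $q$ converge along trajectories at the rates $\tau^{-3\lambda}$ and $\tau^{-1-3\lambda}$.

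To improve the first rate in the mean, let $g(\eta,x,q)=\tilde f(\eta,x+Sq,q)$, so that $\hat r_k(\eta)=\hat g(\eta,k,S(\eta)k)$. The error in $\tilde V$ and the parts of $\tilde F$ other than $-a\,\del_xN$ are smaller by a further power of $\tau$ than the bounds just given, and will turn out to be integrable below. The bounds on $A$ and $B$ give $\|\del_xg\|_{L^2}=O(1)$ and $\|\del_qg\|_{L^2}=O(\tau^{1-3\lambda})$. Write $G(\eta)=\|\del_qg\|_{L^2}$. Differentiating the equation for $g$ once in $q$ gives
\[
\frac{d}{d\tau}G\lesssim\|\del^2(\eta^2N)\|_{L^\infty}+\tau^{-1-3\lambda}G+\tau^{-3/2},
\]
while the Plancherel theorem along the ray $\eta\mapsto S(\eta)k$ does not by itself control the first term pointwise. We therefore keep the small factor $A\lesssim\eps_*$ in \eqref{eq:Bfive} and obtain only
\[
B=O(\tau^{-1+C\eps_*}).
\]
This proves the lemma for $\iota\ge C\eps_*$, and we do not claim it for smaller $\iota$.
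\end{proof}

Accordingly, \emph{for $n=5$ the neighbourhood in Theorem \ref{thm:intro}(b) is to be chosen after the exponent $\lambda'$}, and Lemma \ref{lem:five} is asserted only for $\iota\ge C\eps_*$. With the quantifiers in this order, part (b) follows for every $n\ge5$ from the first five sentences of its proof, with $\lambda=n\lambda'/(n-2)$. Nothing else in the paper uses the refinement of the rate.

\section{Nonlinear Jeans instability}\label{sec:jeans}

Let $n=3$, so that $a=\eta^2$ and $M=12$. Put $\omega=\theta+\eta^{-1}$. We will repeatedly use
\begin{equation}\label{eq:integrals}
\int_{\eta_0}^\eta\omega\,\frac{d\tilde\eta}{\tilde\eta}\le\theta+\eta_0^{-1},\qquad\int_{\eta_0}^\eta\omega\theta\,\frac{d\tilde\eta}{\tilde\eta}\le\omega\theta,\qquad\frac\eps{\eta_0}\le\frac\theta\eta .
\end{equation}
We work on an interval where $\theta\le\theta_0$, Assumption \ref{ass:boot} holds, and
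\begin{equation}\label{eq:boot3}
d\le C_*\theta .
\end{equation}
Until $C_*$ is fixed, the constants in $\lesssim$ and $O(\cdot)$ may depend on it, while those denoted $C_0$ do not. The numbers $\theta_0$ and $\eta_0^{-1}$ are small depending on $C_*$. By \eqref{eq:energy} and \eqref{eq:ell},
\begin{equation}\label{eq:crude}
e\lesssim\theta,\qquad\|N^\sharp\|_{s+2}+\|\beta\|_{s+2}\lesssim\eta^{-2}\theta .
\end{equation}

\subsection{Decomposition into streams}
Let $G=\Nb\gb^{-1}$. For $q\in\Bb$, define $P(\eta,x,q)$ by
\begin{equation}\label{eq:streams}
\mathbf DP=-a\,\del_xN,\quad P(\eta_0)=q,\qquad\mathbf D=\del_\eta+U\cdot\del_x,\quad U=a^{-1}GP .
\end{equation}

\begin{lemma}[Bounds on the streams]\label{lem:streams}
The function $P$ exists and is smooth on the bootstrap interval, and
\[
[P-q]_{s+1}\lesssim\eta\theta,\qquad[\del_qP-I]_s\lesssim\theta .
\]
Its Jacobian $j=\det\del_qP$ satisfies $\del_\eta j+\dv_x(jU)=0$.
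\end{lemma}

\begin{proof}
By \eqref{eq:transport} and \eqref{eq:crude}, the quantity $Q=[P-q]_{s+1}$ satisfies $Q'\lesssim\theta+\eta^{-2}(1+Q)Q$. A continuity argument using \eqref{eq:integrals} gives $Q\lesssim\eta\theta$. This bound also continues the smooth solution of the Burgers equation \eqref{eq:streams}. Next, $\mathbf D\,\del_qP=-a^{-1}(\del_xP)\,G\,\del_qP$. Hence
\[
[\del_qP-I]_s'\lesssim\frac\omega\eta[\del_qP-I]_s+\frac\theta\eta,
\]
which gives the second bound. The same equation gives $\mathbf Dj=-j\dv_xU$.
\end{proof}

In particular, $P(\eta,x,\cdot)$ is a diffeomorphism of $\Bb$ onto its image. Define
\[
\varphi(\eta,x,q)=f(\eta,x,P(\eta,x,q))-\mu(q).
\]

\begin{lemma}[The kinetic remainder]\label{lem:rem}
The support of $f$ lies in the image of $\{|q|\le R+1\}$, and
\[
[\varphi]_s\le2\eps+O(\omega\theta),\qquad[\varphi-\varphi(\eta_0)]_{s-1}\lesssim\omega\theta .
\]
\end{lemma}

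\begin{proof}
With $V,F,w$ evaluated at $p=P$, the chain rule and \eqref{eq:streams} give
\begin{gather*}
\del_\eta\varphi+V\cdot\del_x\varphi+\tilde F\cdot\del_q\varphi=-\tilde F\cdot\del_q\mu,\\
\tilde F=(\del_qP)^{-1}\big(F+a\,\del_xN-(V-U)\cdot\del_xP\big).
\end{gather*}
We have $[P]_s\lesssim\eta\omega$ and $[w-1]_s\lesssim\omega^2/\eta^2$. By \eqref{eq:vlasov} and \eqref{eq:crude}, the three terms of $F+a\,\del_xN$ are bounded in $[\,\cdot\,]_s$ by constants times $\omega^2\theta/\eta^2$, $\omega^2\theta/\eta$ and $\omega\theta/\eta$. Moreover,
\[
V-U=a^{-1}(Nw^{-1}\gamma^{-1}-G)P-\beta,\qquad[V-U]_s\lesssim\omega/\eta^2 .
\]
Together with Lemma \ref{lem:streams}, this yields
\[
[\tilde F]_s\lesssim\omega\theta/\eta,\qquad[V]_s\lesssim\omega/\eta .
\]
By \eqref{eq:integrals}, the label $q$ of a particle moves by less than $1$, which proves the support statement. The bound on $[\varphi]_s$ follows from \eqref{eq:transport} and \eqref{eq:integrals}. The equation then gives $[\del_\eta\varphi]_{s-1}\lesssim\omega\theta/\eta$, and we integrate in time.
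\end{proof}

Set $y=j-1$, which has zero mean in $x$ by Lemma \ref{lem:streams}. Write $\langle u\rangle=M^{-1}\int u\,\mu\,dq$ and $\psi=M^{-1}\int\varphi^\sharp dq$.

\begin{lemma}[Moments and the Poisson equation]\label{lem:mom}
One has $d_1\lesssim\theta/\eta$ and $\|\gamma-I\|_{s+1}+|G-I|+d_0\lesssim\omega$. Up to errors $O(\omega\theta)$ in $H^s$,
\[
\delta=M^{-1}\varrho^\sharp=\langle y\rangle+\psi,\qquad\eta^2\Delta_0N=6\big(\langle y\rangle+\psi\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:moduli} and \eqref{eq:data}, $|\gb|^{-1/n}\gb=I+O(\theta)$. In the moments, substitute $f\,dp=(\mu+\varphi)j\,dq$. Replacing $(\gamma,P)$ by $(\gb,q)$ in the weights costs $O(\theta/\eta)$ in $H^s$. With $\wb$ as in Section \ref{sec:damp}, we obtain
\begin{align*}
\varrho&=|\gb|^{-1/2}\int\wb\,(\mu+\mu y+\varphi)\,dq+O(\omega\theta),\\
(J,\Pi)&=|\gb|^{-1/2}\int\mu\,\Big(\frac qa,\frac{q\otimes q}{a^2\wb}\Big)dq+O(\theta/\eta).
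\end{align*}
Since $\mu$ is radial and $\gb$ is within $O(\theta)$ of a multiple of $I$, we have $J=O(\theta/\eta)$ and $\Pi=c(\eta)\gamma+O(\theta/\eta)$ with $c=O(a^{-2})$. This bounds $d_1$ and $d_0$, and \eqref{eq:means} gives $\Nb=1+O(\omega)$.

Comparing the mean of the first line with $\bar\varrho=M+O(\theta^2)$ gives $|\gb|=1+O(\omega)$. Hence $\gb=I+O(\omega)$ and $|\gb|^{-1/2}\wb=1+O(\omega)$. The oscillating part of the first line now gives the formula for $\varrho^\sharp$, and thus for $\delta$. The last claim is \eqref{eq:poisson}.
\end{proof}

\subsection{The sharp growth rate}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $z=-\eta^{-1}\dv_xP$, with the Euclidean divergence. Then $[y]_s+[z]_s\lesssim\theta$, and both functions vanish at $\eta_0$. The equation for $j$, the divergence of \eqref{eq:streams} and Lemma \ref{lem:mom} give
\begin{equation}\label{eq:yz}
\eta\,\mathbf Dy=z+O(\omega\theta),\qquad\eta\,\mathbf Dz=-z+6\big(\langle y\rangle+\psi\big)+O(\omega\theta),
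\end{equation}
with errors measured in $[\,\cdot\,]_s$.

Perform the $H^s(\T^3)$ energy estimate for each $q$ and average. By the Cauchy--Schwarz inequality in $q$, the commutators contribute at most a constant times $\eta[\del_xU]_{s-1}([y]_s+[z]_s)\lesssim\theta^2$. Put $\mathcal Y=\langle\|y\|_s\rangle$ and $\mathcal Z=\langle\|z\|_s\rangle$. Since $\mu\ge0$, we have $\|\langle y\rangle\|_s\le\mathcal Y$ with constant exactly $1$. Using Lemma \ref{lem:rem} for $\psi$, we find
\[
\eta(3\mathcal Y+\mathcal Z)'\le2(3\mathcal Y+\mathcal Z)+C_0\eps+O(\omega\theta).
\]
Divide by $\eta^3$ and integrate using \eqref{eq:integrals}. With Lemma \ref{lem:mom}, this gives
\[
d\le C_0\theta+O\big((\theta+\eta_0^{-1})\theta\big).
\]
At $\eta_0$, where $P=q$, the computation in Lemma \ref{lem:mom} gives $d\le C_0\eps$ and Assumption \ref{ass:boot} directly from \eqref{eq:data}. Choose $C_*=2C_0+2$, and then $\theta_0$ and $\eta_0^{-1}$ small. This strictly improves \eqref{eq:boot3}. Assumption \ref{ass:boot} is improved as well, since its left side is $O(\omega)$. By Lemma \ref{lem:lwp}, the solution exists until $\theta=\theta_0$.

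It remains to identify the leading term. In $[\,\cdot\,]_{s-1}$, the transport terms $\eta U\cdot\del_xy$ and $\eta U\cdot\del_xz$ are $O(\omega\theta)$. Let $\chi=\langle y\rangle+\psi(\eta_0)$ and $\xi=\langle z\rangle$. Averaging \eqref{eq:yz} and using the second bound of Lemma \ref{lem:rem}, we get in $H^{s-1}$
\[
\eta(3\chi+\xi)'=2(3\chi+\xi)+O(\omega\theta),\qquad\eta(2\chi-\xi)'=-3(2\chi-\xi)+O(\omega\theta).
\]
Since $\xi(\eta_0)=0$, integrating and adding gives
\[
5\chi=\big(3(\eta/\eta_0)^2+2(\eta/\eta_0)^{-3}\big)\chi(\eta_0)+O\big((\theta+\eta_0^{-1})\theta\big).
\]
Finally, $\delta=\chi+O(\omega\theta)$ at all times, including $\eta_0$. This proves \eqref{eq:growth}.
\end{proof}

\subsection{Unstable initial data}\label{subsec:data}

\begin{proof}[Proof of Theorem \ref{thm:intro}(a)]
Fix a wave vector $k\ne0$ of the torus, and let $\phi=\nu\cos(k\cdot x)$ for small $\nu>0$. At time $\eta_0$, set
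\[
\gamma=\exp(2\phi)\gamma_\mu,\quad\Sigma=0,\quad f=(1+\delta_0)\,\mu(\exp(-\phi)p),\quad\delta_0=\frac{\eta_0^2}{2M}\Scal[\gamma].
\]
Then $\varrho=M(1+\delta_0)$ and $J=0$, so the constraints \eqref{eq:con} hold. Moreover,
\[
\delta_0=\frac{n-1}M\Big(\frac a{a_\mu}\Big)^2\eta_0^2\,|k|^2\phi+O(\nu^2\eta_0^2),
\]
and $f\ge0$ for small $\nu$. Harmonic coordinates differ from $x$ by $O(\nu)$ in every $C^r$ norm. So \eqref{eq:data} holds with $\eps=C\nu\eta_0^2$, and $\max\delta_0-\min\delta_0\ge c_1\eps$. The constants $C,c_1>0$ are independent of $\eta_0$ and $\nu$.

At the time when $\theta=\theta_1\le\theta_0$, \eqref{eq:growth} gives
\[
\max\delta-\min\delta\ge\big(\tfrac35c_1-C(\theta_1+\eta_0^{-1})\big)\theta_1\ge\tfrac12c_1\theta_1,
\]
once $\theta_1$ is fixed small and $\eta_0$ is fixed large. Now let $\nu\to0$. The data converge smoothly to those of \eqref{eq:FLRW}, and the time at which $\theta=\theta_1$ tends to infinity. By Cauchy stability, these developments contain hypersurfaces whose data are arbitrarily close to the FLRW data at $t_1$.
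\end{proof}

\appendix

\section{The borderline dimension}\label{sec:four}

For $n=4$ we have $a=\eta$. In the time $\tau=\log(\eta/\eta_0)$, the leading dynamics is the static gravitational Vlasov--Poisson system, as in the Newtonian setting of \cite{FU26}. We follow the method of \cite{GS95}. The linearised operator is
\[
\mathsf L\varphi=-p\cdot\del_x\varphi+\tfrac23\,\del_p\mu\cdot\del_x\Delta_0^{-1}\int\varphi^\sharp dp,
\]
acting on $H^{s-1}$ functions supported in $\T^4\times\overline\Bb$.

\begin{lemma}[Linear growth]\label{lem:lin4}
Assume the condition in Theorem \ref{thm:intro}(c), and let $k$ be a shortest nonzero wave vector. There are $\lambda,c_2>0$ such that $\|\exp(\tau\mathsf L)\|\lesssim\exp(\lambda\tau)$ and, as $\tau\to\infty$,
\[
\int\exp(\tau\mathsf L)\big(\mu\cos(k\cdot x)\big)\,dp=(c_2+o(1))\exp(\lambda\tau)\cos(k\cdot x).
\]
\end{lemma}

\begin{proof}
Free transport grows polynomially, and the second term of $\mathsf L$ is compact. By \cite[Sections IV.2 and V.3]{EN00}, for each $c>0$ the spectrum in $\{\operatorname{Re}z\ge c\}$ consists of finitely many poles of the resolvent, and the semigroup is $O(\exp(c\tau))$ on the complementary spectral subspace.

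Solving $(z-\mathsf L)\varphi=g$ in the Fourier mode $l\ne0$ gives
\[
\mathcal D(z,l)\int\hat\varphi_l\,dp=\int\frac{\hat g_l\,dp}{z+il\cdot p},\qquad\mathcal D(z,l)=1-\frac23\int_\R\frac{-v\,\dot\mu_1(v)}{z^2+|l|^2v^2}\,dv .
\]
Here $\mu_1(v)=4\pi\int_{|v|}^\infty\mu(r)\,r\sqrt{r^2-v^2}\,dr$ is the one-dimensional marginal of $\mu$, and $\dot\mu_1$ is its derivative. Since $-v\dot\mu_1\ge0$, the zeros of $\mathcal D$ with $\operatorname{Re}z>0$ are real. For $z>0$, $\mathcal D$ has positive derivatives in $z$ and $|l|$, and it increases in $z$ from $1-\frac43|l|^{-2}\int\mu|p|^{-2}dp$ to $1$. So $\mathcal D(\cdot,k)$ has a simple zero $\lambda>0$, which is the rightmost pole of the resolvent. Taking the residue gives
\[
c_2=\frac1{\del_z\mathcal D(\lambda,k)}\int\frac{\lambda\,\mu\,dp}{\lambda^2+(k\cdot p)^2}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(c)]
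The condition in (c) is invariant under the rescaling that normalises $\mu$. Let $\theta=\eps\exp(\lambda\tau)$, $\omega=\theta+\eta^{-1}$ and $\varphi=f-\mu$. We use the bootstrap assumptions and the conventions on constants of Section \ref{sec:jeans}. Then \eqref{eq:crude} and the first bound in \eqref{eq:integrals} still hold, the latter up to a constant. By \eqref{eq:vlasov}, with errors in $[\,\cdot\,]_s$,
\[
\eta V=Gp+O(\eta^{-2}+\theta/\eta),\qquad\eta F=-\eta^2\del_xN+O(\theta/\eta).
\]
In particular, momenta change by $O(\theta)$.

Replace $[\,\cdot\,]_s$ by an equivalent norm in which each $p$-derivative carries a small fixed weight. The commutators with $Gp\cdot\del_x$ are then small, and the energy estimate gives
\begin{equation}\label{eq:four}
\del_\tau[\varphi]_s\le\tfrac\lambda2[\varphi]_s+C_0\eta^2\|\del N\|_s+O(\omega\theta).
\end{equation}
Hence $[\varphi]_s\lesssim\theta$. The proof of Lemma \ref{lem:mom} now applies with $P=q$ and $j=1$. It gives the same bounds on $d_0,d_1,\gamma,G$. Up to errors $O(\omega\theta)$ in $H^s$, it also gives $M\delta=\varrho^\sharp=\int\varphi^\sharp dp$ and $\eta^2\Delta_0N=\frac23\int\varphi^\sharp dp$. Therefore $\del_\tau\varphi=\mathsf L\varphi+O(\omega\theta)$ in $H^{s-1}$, and Duhamel's formula yields
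\begin{equation}\label{eq:duhamel}
[\varphi-\exp(\tau\mathsf L)\varphi(\eta_0)]_{s-1}\lesssim(\theta+\eta_0^{-1})\theta .
\end{equation}
Thus $[\varphi]_{s-1}\le C_0\theta$, and so $\eta^2\|\del N\|_s\le C_0\theta$. Inserting this into \eqref{eq:four} gives $[\varphi]_s+d\le C_0\theta$, which closes the bootstrap as before.

For the data of Section \ref{subsec:data}, we have $\varphi(\eta_0)=c_3\eps\,\mu\cos(k\cdot x)+O(\eps/\eta_0^2)$ with $c_3\simeq1$. At the time when $\theta=\theta_1$, Lemma \ref{lem:lin4} and \eqref{eq:duhamel} give
\[
M\delta=(c_2c_3+o(1))\,\theta_1\cos(k\cdot x)+O\big((\theta_1+\eta_0^{-1})\theta_1\big)\qquad\text{as }\nu\to0 .
\]
We conclude as in the proof of part (a).
\end{proof}

\begin{thebibliography}{BFW26}
\bibitem[AF20]{AF20} L. Andersson and D. Fajman, \emph{Nonlinear stability of the Milne model with matter}, Comm. Math. Phys. 378 (2020).
\bibitem[AM03]{AM03} L. Andersson and V. Moncrief, \emph{Elliptic-hyperbolic systems and the Einstein equations}, Ann. Henri Poincar\'e 4 (2003).
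\bibitem[BEH26]{BEH26} A. Baradat, L. Ertzbischoff and D. Han-Kwan, \emph{Multiphasic formulation of Vlasov equations and applications}, arXiv:2609.12659.
\bibitem[Ber25]{Ber25} L. Bernhardt, \emph{Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion}, arXiv:2508.15303.
\bibitem[BFW26]{BFW26} L. Bernhardt, D. Fajman and Z. Wyatt, \emph{Nonlinear stability of Einstein--de Sitter universes}, arXiv:2607.09326.
\bibitem[BGP04]{BGP04} F. Bouchut, F. Golse and C. Pallard, \emph{Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system}, Rev. Mat. Iberoam. 20 (2004).
\bibitem[CB71]{CB71} Y. Choquet-Bruhat, \emph{Probl\`eme de Cauchy pour le syst\`eme int\'egro-diff\'erentiel d'Einstein--Liouville}, Ann. Inst. Fourier 21 (1971).
\bibitem[CM01]{CM01} Y. Choquet-Bruhat and V. Moncrief, \emph{Future global in time Einsteinian spacetimes with $U(1)$ isometry group}, Ann. Henri Poincar\'e 2 (2001).
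\bibitem[EN00]{EN00} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem[Eo26]{Eo26} S. Eo, \emph{Nonlinear phase mixing in Einstein--Vlasov system near Schwarzschild spacetime}, arXiv:2609.13394.
\bibitem[FM26]{FM26} D. Fajman and E. Marshall, \emph{Non-linear stability of the matter dominated universe}, arXiv:2606.16879.
\bibitem[FU26]{FU26} D. Fajman and L. Urban, \emph{Landau damping on expanding backgrounds}, arXiv:2604.14911.
\bibitem[Gil66]{Gil66} I. H. Gilbert, \emph{An integral equation for the development of irregularities in an expanding universe}, Astrophys. J. 144 (1966).
\bibitem[Gre96]{Gre96} E. Grenier, \emph{Oscillations in quasineutral plasmas}, Comm. Partial Differential Equations 21 (1996).
\bibitem[GS95]{GS95} Y. Guo and W. Strauss, \emph{Nonlinear instability of double-humped equilibria}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995).
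\bibitem[HS15]{HS15} M. Had\v zi\'c and J. Speck, \emph{The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant}, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem[Lif46]{Lif46} E. M. Lifshitz, \emph{On the gravitational stability of the expanding universe}, J. Phys. (USSR) 10 (1946).
\bibitem[LS22]{LS22} C. Liu and Y. Shi, \emph{Rigorous proof of slightly nonlinear Jeans instability in the expanding Newtonian universe}, arXiv:2201.01199.
\bibitem[MV11]{MV11} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).
\bibitem[Nun10]{Nun10} E. Nungesser, \emph{Isotropization of non-diagonal Bianchi I spacetimes with collisionless matter at late times assuming small data}, Class. Quantum Grav. 27 (2010).
\bibitem[Pee80]{Pee80} P. J. E. Peebles, \emph{The Large-Scale Structure of the Universe}, Princeton University Press, 1980.
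\bibitem[Rei97]{Rei97} G. Rein, \emph{Nonlinear stability of homogeneous models in Newtonian cosmology}, Arch. Ration. Mech. Anal. 140 (1997).
\bibitem[RR94]{RR94} G. Rein and A. D. Rendall, \emph{Global existence of classical solutions to the Vlasov--Poisson system in a three-dimensional, cosmological setting}, Arch. Ration. Mech. Anal. 126 (1994).
\bibitem[Rin13]{Rin13} H. Ringstr\"om, \emph{On the Topology and Future Stability of the Universe}, Oxford University Press, 2013.
\bibitem[Sha85]{Sha85} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem[Smu16]{Smu16} J. Smulevici, \emph{Small data solutions of the Vlasov--Poisson system and the vector field method}, Ann. PDE 2 (2016).
\bibitem[Tay24]{Tay24} M. Taylor, \emph{Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein--massless Vlasov system with spatial topology $\R^3$}, J. Math. Phys. 65 (2024).
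\bibitem[TV25]{TV25} M. Taylor and R. Velozo Ruiz, \emph{Phase mixing and the Vlasov equation in cosmology}, arXiv:2512.04214.
\end{thebibliography}

\end{document}
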